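\documentclass[11pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Teich}{\mathcal T}
\newcommand{\mult}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}

\title{Simple length spectra over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a generic hyperbolic surface, distinct simple closed geodesics have distinct lengths. The known argument gives no information about surfaces with algebraic traces, which are the setting of the Markov uniqueness conjecture. We prove that surfaces with this property exist over $\QQ$, and also over rings of algebraic integers. Both kinds are dense in every Teichm\"uller space of finite type. More generally, for any given $k$ we exclude all accidental coincidences among the lengths of geodesics with at most $k$ self-intersections.

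The proof compares the sizes of traces at finitely many places of a number field. Its main ingredient is a Lipschitz estimate in Dehn--Thurston coordinates that holds at real and $p$-adic places alike.
\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

\subsection{Motivation}

How many simple closed geodesics on a hyperbolic surface $Y$ can have the same length? Let $\mult(Y)$ denote the supremum of this number over all lengths. Rivin conjectured that $\mult(Y)$ is bounded in terms of the topology of $Y$, see~\cite{Schmutz}. For the modular torus, the equality $\mult(Y)=6$ is the Markov uniqueness conjecture of Frobenius from 1913. Even the finiteness of $\mult(Y)$ is reported as open for this surface~\cite{GMS}.

McShane and Parlier~\cite{MP} asked whether there are surfaces with $\mult(Y)=1$, and they answered this by Baire's theorem: each pair of simple curves has equal length on a hypersurface in Teichm\"uller space, and there are countably many pairs. They also proved that the union of these hypersurfaces meets every non-constant path. So the property $\mult(Y)=1$ is not stable under approximation, and the countably many surfaces with algebraic traces could all lie in this union. This leaves the following problem.

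\paragraph{Problem.}
Is there a hyperbolic surface of a given type with algebraic traces and $\mult(Y)=1$? Can the traces be algebraic integers, as they are for the modular torus?

\medskip
We know of no earlier example of a closed surface with algebraic traces for which $\mult(Y)$ was proved to be finite. Two natural attempts run into difficulties.

1. A point whose coordinates have large and rapidly increasing heights avoids all hypersurfaces of bounded degree and height. However, the degrees and heights of our hypersurfaces are unbounded.

2. One can try to tell traces apart by their denominators. But a prime assigns only one integer to each curve, and if the traces are algebraic integers then there are no denominators to use.

\subsection{Main theorem}

Throughout, $S$ is a connected oriented surface of finite type and negative Euler characteristic, possibly with punctures, whose pants decompositions consist of $r\geq1$ curves. Let $\Teich$ be the Teichm\"uller space of complete hyperbolic structures of finite area on $S$. We call $Y\in\Teich$ \emph{rational} if its Fuchsian group is conjugate into $\PSL_2(\QQ)$. We call it \emph{integral} if this group is conjugate into $\PSL_2(\mathcal O_E)$, where $\mathcal O_E$ is the ring of integers of a number field $E\subset\RR$. Geodesics are unoriented. Two closed curves are \emph{length equivalent} if their geodesic lengths agree at every point of $\Teich$.

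\begin{theorem}[Main theorem, geometric version]\label{thmIntro}
Let $k\geq0$. Every non-empty open subset of $\Teich$ contains a rational surface and an integral surface, each with the following properties.
\begin{enumerate}
\item The ratio of the lengths of any two distinct simple closed geodesics is irrational. In particular $\mult(Y)=1$.
\item Two closed geodesics with at most $k$ self-intersections each have the same length only if they are length equivalent.
\end{enumerate}
\end{theorem}

This solves both parts of the problem for all $S$. The bound $k$ cannot be dropped in general, see Section~\ref{secLimits}.

\paragraph{Interpretation as a zero test.}
Every integer polynomial in traces is an integer combination of traces of multicurves. In Theorem~\ref{thmMain} we construct, for each $N$, a representation over a number field at which no non-trivial sum of at most $N$ signed multicurve traces vanishes. The multicurves may be arbitrarily complicated. Thus a single example decides infinitely many potential identities of unbounded degree.

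\paragraph{Markov's equation.}
For the once-punctured torus we obtain a solution of $x^2+y^2+z^2=xyz$ in real algebraic integers such that the numbers in its Markov tree, indexed as usual by $\QQ\cup\{\infty\}$, are pairwise distinct. An explicit rational solution with this property is $(83/35,\,83/21,\,83/15)$, see Section~\ref{secExample}.

\paragraph{Basic idea.}
An algebraic number is non-zero as soon as it is non-zero at one place, and this need not be the place that defines $Y$. We prescribe finitely many auxiliary places, at which the Fenchel--Nielsen length parameters are large and the twist parameters are much larger. There, the logarithm of the size of a trace is roughly a piecewise linear function of the Dehn--Thurston coordinates. Given $N$ multicurves, a counting argument finds a place at which these approximations are pairwise far apart.

At a real place the error of the approximation can be as large as a constant times the number of crossings, whereas the gap between two long multicurves may stay bounded. We overcome this by showing that the \emph{difference} of the two errors is controlled by the difference of the coordinates.

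\subsection{History}

\paragraph{Multiplicities.}
For the Markov uniqueness conjecture we refer to Aigner~\cite{Aigner}. The best upper bound recorded in~\cite{GMS} for the number of simple closed geodesics of length $\ell$ on the modular torus is $O((\log\ell)^2)$, due to Doan, Li and Nguyen~\cite{DLN}. Gaster, Mart\'inez-Granado and Simon~\cite{GMS} showed that $\mult(Y)$ grows faster than any polynomial in $|\chi(Y)|$ along the principal congruence surfaces. For non-simple geodesics, multiplicities are always unbounded by Horowitz~\cite{Horowitz} and Randol~\cite{Randol}, because there are large families of length equivalent curves. Rational surfaces were studied by Takeuchi~\cite{Takeuchi}.

\paragraph{Traces and valuations.}
The relation between valuations of traces and intersection numbers goes back to Morgan and Shalen~\cite{MorganShalen}. Maloni and Series~\cite{MaloniSeries} read off Dehn--Thurston coordinates from the top terms of trace polynomials. Closest to our argument is the work of March\'e and Simon~\cite{MarcheSimon}, who study functions on the character variety through valuations for which a single multicurve dominates. On a closed surface of genus $g$, they show that the valuation of a measured lamination separates all multicurves exactly when its rational rank is $6g-6$. The valuations of a number field have rank one, so we have to use several places and let the choice depend on the multicurves.

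\paragraph{Identity testing.}
Testing a polynomial identity at a point with coordinates of successively larger size is a classical device, known as Kronecker substitution. Matschke~\cite{Matschke} gives a version for arbitrary irreducible varieties, in which the sizes depend on the degree and height of the identity. We use successively larger scales in the same way, but they depend only on the number of terms.

\section{Prerequisites}

\subsection{Fenchel--Nielsen parameters}

Cut $S$ into pairs of pants and annuli with oriented cores $c_1,\ldots,c_r$. The $j$'th annulus has two boundary circles $j^-$ and $j^+$, which we call \emph{sides} and orient parallel to $c_j$. Choose a base point on every side, and a simple arc $\eta_j$ across the annulus from the base point of $j^-$ to that of $j^+$.

Let $\lambda=(\lambda_1,\ldots,\lambda_r)$ and $u=(u_1,\ldots,u_r)$ be variables. An integer polynomial is \emph{primitive} if it is non-zero modulo every prime. We need the following integral form of the Fenchel--Nielsen construction.

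\begin{lemma}[Holonomy]\label{lemFN}
There are a primitive polynomial $D\in\ZZ[\lambda]$ divisible by $\lambda_1\cdots\lambda_r$, and an $\SL_2$-local system on $S$ over the ring $\ZZ[\lambda,u][1/(Du_1\cdots u_r)]$ with frames at the base points, such that the following holds.
\begin{enumerate}
\item The sides $j^\pm$ have holonomy $-\diag(\lambda_j,\lambda_j^{-1})$, the arc $\eta_j$ has holonomy $\diag(u_j,u_j^{-1})$, and simple loops around punctures have trace $-2$.
\item At each point of $\Omega:=\{(\lambda,u)\in\RR^{2r}\mid \lambda_j>1,\ u_j>0,\ D(\lambda)\neq0\}$, the holonomy $\rho$ lifts that of a surface $Y(\lambda,u)\in\Teich$. The map $Y:\Omega\to\Teich$ is continuous and has dense image.
\item For an essential arc in a pair of pants that joins two base points (possibly equal), all four entries of its holonomy are non-zero elements of $\ZZ[\lambda,1/D]$.
\end{enumerate}
\end{lemma}

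\begin{proof}
Label the three ends of a pair of pants by $x,y,z$, where the label is $-\lambda_j$ for a side $j^\pm$ and $-1$ for a puncture. Send two standard generators of its fundamental group to
\[
\begin{pmatrix}x&1\\0&x^{-1}\end{pmatrix}
\quad\text{and}\quad
\begin{pmatrix}y&0\\z+z^{-1}-xy-(xy)^{-1}&y^{-1}\end{pmatrix}.
\]
Their product has trace $z+z^{-1}$. For real $\lambda_j>1$ all three traces are at most $-2$, so this is the holonomy of a hyperbolic pair of pants~\cite[Sect.~4]{Goldman}. Its orientation does not depend on $\lambda\in(1,\infty)^r$, by continuity. After conjugating by $\diag(1,-1)$ if necessary, it agrees with that of $S$.

The holonomy of a side $j^\pm$ has entries in $\ZZ[\lambda^{\pm1}]$ and eigenvalues $-\lambda_j,-\lambda_j^{-1}$. Choose corresponding eigenvectors in $\ZZ[\lambda]^2$ that are non-zero modulo every prime $p$. The eigenvalues remain distinct in $\mathbb F_p(\lambda)$, so the determinant of the two eigenvectors is primitive. Dividing the second vector by this determinant gives our frame. Let $D$ be the product of all these determinants and $\lambda_1\cdots\lambda_r$; it is primitive by Gauss' lemma. Gluing across the annuli by $\diag(u_j,u_j^{-1})$ yields the local system and proves~1.

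On $\Omega$ this glues consistently oriented hyperbolic pairs of pants along geodesics of length $2\log\lambda_j$. The $j$'th twist is $\pm2\log u_j$ plus a continuous function of $\lambda$. Hence 2 follows from the Fenchel--Nielsen parametrization of $\Teich$.

For 3, specialize to a point of $\Omega$. A lift of the arc joins two distinct boundary geodesics of the universal cover of the pair of pants. An entry vanishes only if these geodesics share an endpoint. This is impossible for distinct axes of a discrete group.
\end{proof}

\subsection{Multicurves}\label{secDT}

A \emph{multicurve} is an isotopy class of a finite, possibly empty, disjoint union of essential non-peripheral simple closed curves. Write it as $M=\sum_i q_i\gamma_i$ with pairwise non-isotopic $\gamma_i$ and integers $q_i\geq1$. There are at most $r$ summands. Its \emph{trace} is
\[
T_M:=\prod_i\tr\rho(\gamma_i^{q_i}),\qquad T_\emptyset:=1.
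\]
These are the ``bracelets'' of~\cite{Thurston}. The \emph{weight} of a finite formal sum $\sum_M n_MM$ with $n_M\in\ZZ$ is $\sum_M|n_M|$.

We recall the Dehn--Thurston normal form, see~\cite[Sect.~1.2]{PennerHarer}. Let $m_j$ be the intersection number of $M$ and $c_j$. We isotope $M$ so that it meets each side $j^\pm$ in $m_j$ points, all within a short interval around the base point. We extend the frame over this interval, and we number the points by their \emph{positions} $0,\ldots,m_j-1$ in the direction of $c_j$.

\paragraph{Arcs in the pairs of pants.}
In a pair of pants with ends $1,2,3$, fix disjoint arcs $12$, $23$, $31$ between the intervals. Let the arc $11$ be the frontier of a thin neighborhood of the union of the arc $12$ and the end $2$, and define $22$ and $33$ cyclically. The multicurve consists there of \emph{bands} of parallel copies of these six \emph{model arcs}. If it meets the ends in $x_1,x_2,x_3$ points, with $x_i=0$ at a puncture, then the bands $12$ and $11$ have widths
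\[
\max\big(0,\min(x_1,x_2,\tfrac{x_1+x_2-x_3}2)\big)
\quad\text{and}\quad
\max\big(0,\tfrac{x_1-x_2-x_3}2\big),
\]
and similarly for the others. We discard the model arcs that end at a puncture.

At most four band ends meet each side, and they do so in a fixed order. Hence each band end occupies an interval of positions, and each band matches the positions at its two ends by a map $x\mapsto\pm x+e$, whose sign depends only on the model arc. The endpoints of the intervals and the offsets $e$ are fixed affine functions of the widths. In particular they are Lipschitz functions of $m=(m_1,\ldots,m_r)$.

\paragraph{Strands in the annuli.}
If $m_j>0$, there is an integer $t_j$ such that the strand starting at position $x$ of $j^-$ ends at position $x'$ of $j^+$, where
\begin{equation}\label{eqStrand}
x+t_j=x'+\tau m_j .
\end{equation}
Here $\tau\in\ZZ$ is the \emph{winding number} of the strand relative to $\eta_j$. The winding numbers take at most two values, which are consecutive, and their sum over all strands is $t_j$. By Lemma~\ref{lemFN}, the strand has holonomy
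\begin{equation}\label{eqStrandHolonomy}
\pm\diag\big(u_j\lambda_j^\tau,\ (u_j\lambda_j^\tau)^{-1}\big).
\end{equation}
If $m_j=0$, let $t_j\geq0$ be the number of copies of $c_j$ in $M$.

We fix a normal form for every multicurve. The pair $(m,t)\in\ZZ^{2r}$ determines $M$.

\subsection{Integral points}

We will use the following special case of Moret-Bailly's theorem on Skolem problems, applied to the open subscheme $\{G\neq0\}$ of affine space.

\begin{theorem}[{\cite[Th\'eor\`eme 1.3]{MoretBailly}}]\label{thmMB}
Let $G\in\ZZ[x_1,\ldots,x_d]$ be primitive, and let $E_0$ be a totally real number field. Let $\Sigma$ be a proper subset of its set of real places. For each $v\in\Sigma$ let $W_v\subseteq\RR^d$ be non-empty and open. Then there are a finite extension $E/E_0$ and a point $x\in\mathcal O_E^d$ with $G(x)\in\mathcal O_E^\times$, such that every embedding $E\to\mathbb C$ above any $v\in\Sigma$ is real and maps $x$ into $W_v$.
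\end{theorem}

\section{A Lipschitz inequality for traces}

In this section $F$ is $\RR$ with its usual absolute value, or $\QQ_p$ with the absolute value normalized by $\log|p|=-1$. For $u\in(F^\times)^r$ we write $\log|u|$ for the vector $(\log|u_j|)_j$. The symbol $\|\cdot\|$ denotes the $\ell^1$-norm.

\begin{definition}
Let $B\geq2$. A point $(\lambda,u)\in F^{2r}$ is \emph{$B$-bounded} if $D(\lambda)u_1\cdots u_r\neq0$, if $|\lambda_j|>2$ for all $j$, and if all entries of the holonomies of the model arcs have absolute values in $(B^{-1},B)$.

A multicurve is \emph{$\delta$-dominated} at $(\lambda,u)$, with signs $\eps\in\{\pm1\}^r$, if $\eps_j=1$ whenever $m_j=0$, and if
\begin{equation}\label{eqDominated}
(1+|\tau|)\,|u_j\lambda_j^\tau|^{-2\eps_j}\leq\delta
\end{equation}
for all $j$ and all its winding numbers $\tau$ in the $j$'th annulus. Its \emph{signed coordinates} are $\mu:=(\eps_jm_j)_j$ and $\theta:=(\eps_jt_j)_j$.
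\end{definition}

Winding numbers, positions and coordinates are always measured with the usual absolute value. Note that $B$-boundedness does not restrict the size of $u$, and that $(\mu,\theta)$ determines $(m,t)$.

\begin{theorem}[Lipschitz inequality]\label{thmLipschitz}
For every $B\geq2$ there are $\delta>0$ and $C>0$, depending only on $B$ and $S$, with the following property. Suppose that $M$ and $M'$ are $\delta$-dominated at a $B$-bounded point, with signed coordinates $(\mu,\theta)$ and $(\mu',\theta')$. Then $T_M$ and $T_{M'}$ are non-zero at this point, and
\[
\Big|\log\Big|\frac{T_M}{T_{M'}}\Big|-\langle\mu-\mu',\log|u|\rangle-\langle\theta-\theta',\log|\lambda|\rangle\Big|
\ \leq\ C\|\mu-\mu'\|+\|\theta-\theta'\|+r.
\]
\end{theorem}

We will regard the attracting eigenline as a function of the position and bound its total variation, in the manner of Lasota and Yorke~\cite{LasotaYorke}. For a finitely supported $h:\ZZ\to F$ put $\|h\|:=\sum_x|h(x)|$ and $V(h):=\sum_x|h(x+1)-h(x)|$.

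\begin{lemma}[Cutting and shifting]\label{lemPieces}
Let $h,h':\ZZ\to F$ be finitely supported. Let $\varphi$ be an $F$-valued function that is bounded by $L$ and $L$-Lipschitz on a set containing all values of $h$ and $h'$. For finite intervals $I,I'\subset\ZZ$, integers $e,e'$ and a fixed sign, put
\[
P(x):=1_I(x)\,\varphi(h(\pm x+e)),\qquad P'(x):=1_{I'}(x)\,\varphi(h'(\pm x+e')).
\]
Then $V(P)\leq L(V(h)+2)$, and
\[
\|P-P'\|\leq L\big(\#(I\mathbin{\triangle}I')+|e-e'|\,V(h)+\|h-h'\|\big).
\]
\end{lemma}

\begin{proof}
Each of the two ends of $I$ contributes at most $L$ to $V(P)$, and the interior contributes at most $LV(h)$. For the second bound, use $|\varphi|\leq L$ on $I\mathbin{\triangle}I'$. On $I\cap I'$ use the Lipschitz bound and $\|h(\cdot+e)-h(\cdot+e')\|\leq|e-e'|V(h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmLipschitz}]
Put $L:=4B^2$ and assume $\delta\leq1/(8B^4)$. The constants $C_1,C_2,\ldots$ below depend only on $B$ and $S$, and not on $\delta$.

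\paragraph{Slopes.}
Consider a strand of $M$ in the $j$'th annulus, traversed in either direction. By~\eqref{eqStrandHolonomy}, it multiplies one coordinate of a vector by $\pm(u_j\lambda_j^\tau)^{\eps_j}$ and the other by the inverse. Call the former the \emph{leading} coordinate. Which of the two is leading depends only on $\eps_j$ and on the direction. The \emph{slope} of a vector is its other coordinate divided by its leading one. The strand multiplies slopes by
\[
w_{j,\tau}:=(u_j\lambda_j^\tau)^{-2\eps_j}.
\]

Next consider an oriented arc of $M$ in a pair of pants. Order the coordinates at its start as for the preceding strand, and at its end as for the following strand, each time with the leading coordinate first. Its holonomy becomes a matrix $(a_{il})$ of determinant $\pm1$ with $B^{-1}<|a_{il}|<B$. This matrix depends only on the oriented model arc and on the signs $\eps_j$ of the annuli at its two ends. A vector of slope $y$ acquires the slope $f(y)$, and the logarithm of the absolute value of its leading coordinate increases by $g(y)$, where
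\[
f(y):=\frac{a_{21}+a_{22}y}{a_{11}+a_{12}y},\qquad g(y):=\log|a_{11}+a_{12}y|.
\]
On the disc $|y|\leq1/(2B^2)$ we have $(2B)^{-1}\leq|a_{11}+a_{12}y|\leq2B$ and $|a_{21}+a_{22}y|\leq 2B$. Hence both $f$ and $g$ are bounded by $L$ and $L$-Lipschitz there. As $|w_{j,\tau}|\leq\delta$, each map $w_{j,\tau}f$ is a contraction of this disc into itself.

It follows that every oriented component that crosses an annulus has an eigenline whose slope lies in the disc whenever the component enters a pair of pants. Each arc together with the following strand multiplies the size of the leading coordinate by at least $(2B)^{-1}\delta^{-1/2}\geq2$. So the eigenvalue $\xi$ on this line satisfies $|\xi|\geq2$. A copy of $c_j$ has the eigenvalue $\xi=-\lambda_j$, for which $|\xi|\geq2$ as well.

Let $\Lambda(M)$ be the sum of $\log|\xi|$ over all components of $M$, counted with multiplicity. Since $|\xi^q+\xi^{-q}|/|\xi|^q\in[3/4,5/4]$ for $q\geq1$, we obtain $T_M\neq0$ and
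\begin{equation}\label{eqTraceVsLambda}
\big|\log|T_M|-\Lambda(M)\big|\leq r/2.
\end{equation}

For a side $\sigma$ and a position $x$, let $y_\sigma(x)$ be the slope of the above eigenline when the component is oriented into the pair of pants at this point. Let $z_\sigma(x)$ be the slope for the opposite orientation. Extend $y_\sigma$ and $z_\sigma$ by zero to $\ZZ$. Summing over both orientations of all components gives
\begin{equation}\label{eqLambda}
\Lambda(M)=\langle\mu,\log|u|\rangle+\langle\theta,\log|\lambda|\rangle+\mathcal E(M),
\qquad
\mathcal E(M):=\frac12\sum_\beta\sum_{x\in I_\beta}g_\beta(y_{\sigma(\beta)}(x)).
\end{equation}
Here $\beta$ runs over the oriented bands, and $\beta$ starts at the positions $I_\beta$ of the side $\sigma(\beta)$. It remains to compare $\mathcal E(M)$ with $\mathcal E(M')$.

\paragraph{Bounding the variation.}
Each $z_\sigma$ is a sum of at most four pieces
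\begin{equation}\label{eqPantsStep}
1_I(x)\,f_\beta\big(y_{\sigma(\beta)}(\pm x+e)\big),
\end{equation}
one for each oriented band $\beta$ that ends at $\sigma$. By~\eqref{eqStrand},
\begin{equation}\label{eqAnnulusStep}
y_{j^\pm}(x)=\sum_\tau w_{j,\tau}\,1_{[0,m_j)}(x)\,z_{j^\mp}\big(x\mp(t_j-\tau m_j)\big).
\end{equation}
The last sum may run over any finite set of integers that contains the winding numbers of $M$ in this annulus, as all other terms vanish.

Write $V(y):=\sum_\sigma V(y_\sigma)$, and use the same convention for $z$ and for norms. Apply Lemma~\ref{lemPieces} to~\eqref{eqPantsStep} with $\varphi=f_\beta$, and to~\eqref{eqAnnulusStep} with $\varphi$ the identity of the disc of radius $L$. This gives
\[
V(z)\leq C_1(V(y)+1),\qquad V(y)\leq C_1\delta\,(V(z)+1).
\]
For small enough $\delta$ we conclude that $V(y)\leq1$ and $V(z)\leq2C_1$, however long $M$ is.

\paragraph{Comparing the slopes.}
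Mark all objects that belong to $M'$ by a prime, and put $\Delta:=\|\mu-\mu'\|+\|\theta-\theta'\|$. We have $\|m-m'\|\leq\|\mu-\mu'\|$, and
\begin{equation}\label{eqMismatch}
m_j+m_j'=|\mu_j-\mu_j'|\quad\text{if }\eps_j\neq\eps_j'.
\end{equation}

Consider an oriented band. If $\eps$ and $\eps'$ agree at both of its ends, then $f_\beta=f'_\beta$. By Section~\ref{secDT}, the intervals and offsets in~\eqref{eqPantsStep} then differ by $O(\Delta)$, and Lemma~\ref{lemPieces} applies. Otherwise the two widths sum to at most $\Delta$ by~\eqref{eqMismatch}, so the norms of the two pieces sum to at most $L\Delta$. Using $V(y)\leq1$ we get
\begin{equation}\label{eqZ}
\|z-z'\|\leq C_2(\Delta+\|y-y'\|).
\end{equation}

Now consider the $j$'th annulus. If $\eps_j=\eps_j'$, let $\tau$ in~\eqref{eqAnnulusStep} run over the at most four winding numbers of $M$ and $M'$. The factors $w_{j,\tau}$ are the same for both multicurves, and the offsets differ by at most
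\[
|t_j-t_j'|+|\tau|\,|m_j-m_j'|\leq(1+|\tau|)\Delta.
\]
By~\eqref{eqDominated} we have $(1+|\tau|)|w_{j,\tau}|\leq\delta$ for each of these $\tau$. So Lemma~\ref{lemPieces} bounds the difference of corresponding terms by $L\delta(\Delta+\Delta V(z)+\|z-z'\|)$. If $\eps_j\neq\eps_j'$, then $\|y_{j^\pm}\|+\|y'_{j^\pm}\|\leq\delta L\Delta$ by~\eqref{eqMismatch}. Using $V(z)\leq2C_1$ we get
\begin{equation}\label{eqY}
\|y-y'\|\leq C_3\delta\,(\Delta+\|z-z'\|).
\end{equation}
If $C_2C_3\delta\leq1/2$, then \eqref{eqZ} and~\eqref{eqY} imply $\|y-y'\|\leq C_4\delta\Delta$.

\paragraph{Comparing the errors.}
If $\eps$ and $\eps'$ agree at both ends of $\beta$, then $g_\beta=g'_\beta$, and the two inner sums in~\eqref{eqLambda} differ by at most $L\,\#(I_\beta\mathbin{\triangle}I'_\beta)+L\|y-y'\|$. Otherwise they differ by at most $L\|\mu-\mu'\|$, again by~\eqref{eqMismatch}. The intervals depend only on $m$ and $m'$, so
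\[
|\mathcal E(M)-\mathcal E(M')|\leq C_5\|\mu-\mu'\|+C_6\delta\Delta.
\]
Choose $\delta\leq1/C_6$ and $C:=C_5+1$. The theorem follows from~\eqref{eqTraceVsLambda} and~\eqref{eqLambda}.
\end{proof}

\section{Construction of the surfaces}

\subsection{Finitely many places suffice}

\begin{theorem}[Local test sets]\label{thmTest}
Let $N\geq1$, put $H:=2rN+4^rN^2+1$, and let $\Gamma:=\{1,\ldots,H\}^{2r}$. For each $\nu\in\Gamma$ let $F_\nu$ be either $\RR$ or a field $\QQ_p$ with $p>N$. Then there are non-empty open sets
\[
U_\nu\subseteq\{(\lambda,u)\in F_\nu^{2r}\mid D(\lambda)u_1\cdots u_r\neq0\}
\]
with the following property. For every non-zero formal sum $\sum n_MM$ of weight at most $N$ there is a $\nu\in\Gamma$ such that $\sum n_MT_M$ has no zero on $U_\nu$.
\end{theorem}

\begin{proof}
Write $\nu=(a,b)$ with $a,b\in\{1,\ldots,H\}^r$.

\paragraph{Choosing the lengths.}
Fix an integer
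\[
A>\max(8H+4,\ 16r,\ 4r+4\log N).
\]
For each $\nu$, the conditions
\begin{equation}\label{eqSizeLambda}
\big|\log|\lambda_j|-Aa_j\big|<1\qquad(1\leq j\leq r)
\end{equation}
define a non-empty open, and hence Zariski dense, subset of $F_\nu^r$. By Lemma~\ref{lemFN} it contains a point at which $D$ and all entries of the holonomies of the model arcs are non-zero. As $\Gamma$ is finite, there is one $B$ such that all these points, completed by arbitrary $u\in(F_\nu^\times)^r$, are $B$-bounded. Let $\delta$ and $C$ be given by Theorem~\ref{thmLipschitz}.

\paragraph{Choosing the twists.}
Fix an integer $K\geq\max(2AH,\ 8r(C+1))$ such that $(1+h)e^{-h}\leq\delta$ for all $h\geq K/2$. Let $U_\nu$ be the set of $B$-bounded points that satisfy~\eqref{eqSizeLambda} and
\begin{equation}\label{eqSizeU}
\big|\log|u_j|-Kb_j\big|<1\qquad(1\leq j\leq r).
\end{equation}
It is open and non-empty.

\paragraph{Choosing the place.}
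Let a formal sum be given. Its support $\mathcal M$ consists of at most $N$ multicurves. We discard two kinds of indices $\nu$.

First, discard $\nu$ if $|Kb_j+\tau Aa_j|<K/2$ for some $j$ and some winding number $\tau$ of some $M\in\mathcal M$ in the $j$'th annulus. For given $j$, $\tau$ and $a_j$ this holds for at most one $b_j$. So we discard a proportion of at most $2rN/H$ of $\Gamma$.

Second, consider distinct $M,M'\in\mathcal M$ and any sign vectors $\eps,\eps'$ that equal $1$ where $m_j=0$, respectively $m_j'=0$. The resulting signed coordinates are different. Hence
\[
\Phi(a,b):=K\langle\mu-\mu',b\rangle+A\langle\theta-\theta',a\rangle
\]
is a non-zero linear form. Let $R$ be the largest absolute value of its coefficients. Then
\begin{equation}\label{eqR}
R\geq A,\qquad\|\mu-\mu'\|\leq rR/K,\qquad\|\theta-\theta'\|\leq rR/A.
\end{equation}
Discard $\nu$ if $|\Phi(\nu)|<R/2$. After fixing all variables except one whose coefficient is $\pm R$, this holds for at most one value of the remaining variable. Over all pairs and signs we thus discard a proportion of at most $4^rN^2/H$.

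By the choice of $H$ some $\nu$ remains. Fix it, and let $(\lambda,u)\in U_\nu$.

\paragraph{Checking domination.}
Let $\tau$ be a winding number of $M\in\mathcal M$ in the $j$'th annulus, and write $Kb_j+\tau Aa_j=\eps_jh$ with $\eps_j=\pm1$ and $h\geq K/2$. The sign $\eps_j$ is the same for both possible values of $\tau$, since $Aa_j<K$. We have
\[
|\tau|\leq(h+KH)/A\leq h(1+2H)/A\leq h/4.
\]
As $h\geq4$, \eqref{eqSizeLambda} and~\eqref{eqSizeU} give $\eps_j\log|u_j\lambda_j^\tau|\geq h-1-|\tau|\geq h/2$. So the left hand side of~\eqref{eqDominated} is at most $(1+h)e^{-h}\leq\delta$. Thus every $M\in\mathcal M$ is $\delta$-dominated, and in particular $T_M\neq0$.

\paragraph{Finishing the proof.}
For distinct $M,M'\in\mathcal M$, Theorem~\ref{thmLipschitz} together with \eqref{eqSizeLambda}, \eqref{eqSizeU} and~\eqref{eqR} yields
\begin{align*}
\big|\log|T_M|-\log|T_{M'}|\big|
&\geq|\Phi(\nu)|-(C+1)\|\mu-\mu'\|-2\|\theta-\theta'\|-r\\
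&\geq R/2-R/8-R/8-r\ \geq\ A/4-r\ >\ \log N.
\end{align*}
So the largest $|T_M|$ exceeds $N$ times each of the others. In $F_\nu$, the non-zero coefficients $n_M$ have absolute value at least $1$ (here we use $p>N$), and these absolute values sum to at most $N$. Therefore $\sum n_MT_M\neq0$.
\end{proof}

\subsection{Main theorem over number fields}

\begin{theorem}[Main theorem, algebraic version]\label{thmMain}
Let $N\geq1$, and let $W\subseteq\Omega$ be non-empty and open. Then $W$ contains a point $(\lambda,u)$ at which
\begin{equation}\label{eqNonvanishing}
\sum n_MT_M\neq0\quad\text{for every non-zero formal sum of weight at most }N.
\end{equation}
One can choose this point such that $\rho$ takes values in $\SL_2(\QQ)$. One can also choose it such that $\rho$ takes values in $\SL_2(\mathcal O_E)$ for a number field $E\subset\RR$.
\end{theorem}

\begin{proof}
For the rational case, take distinct primes $p_\nu>N$ and apply Theorem~\ref{thmTest} with $F_\nu=\QQ_{p_\nu}$. By weak approximation there is a point of $\QQ^{2r}$ that lies in $W$ and in every $U_\nu$. Each sum in~\eqref{eqNonvanishing} is a rational number that is non-zero in some $\QQ_{p_\nu}$.

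For the integral case, apply Theorem~\ref{thmTest} with all $F_\nu=\RR$. Let $E_0$ be a totally real field of degree at least $\#\Gamma+2$. Assign $W$ and the sets $U_\nu$ to distinct real places of $E_0$, and apply Theorem~\ref{thmMB} with $G=Du_1\cdots u_r$. We obtain a point $(\lambda,u)\in\mathcal O_E^{2r}$ at which $G$ is a unit. By Lemma~\ref{lemFN}, $\rho$ takes values in $\SL_2(\mathcal O_E)$. Each sum in~\eqref{eqNonvanishing} is an element of $E$ that is non-zero under some embedding, and hence under all of them. Finally, embed $E$ into $\RR$ such that the point lies in $W$.
\end{proof}

\section{Lengths of closed geodesics}

\subsection{Geodesics with few self-intersections}

We count self-intersections as the least number of double points of a generic closed curve in the free homotopy class.

\begin{lemma}[Smoothing]\label{lemSmoothing}
If a closed curve $\gamma$ has at most $k$ self-intersections, then $\tr\rho(\gamma)=\sum n_MT_M$ identically in $(\lambda,u)$, for a formal sum of weight at most $2^{2k+1}$.
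\end{lemma}

\begin{proof}
By the identity $\tr X\tr Z=\tr XZ+\tr XZ^{-1}$, the product of the traces of a system of closed curves is a signed sum of the corresponding products for the two smoothings of a double point. The signs do not depend on $\rho$. Smoothing all double points gives at most $2^k$ embedded systems, each with at most $k+1$ components. A trivial or peripheral component contributes the factor $2$ or $-2$. By the binomial theorem, $(\tr X)^q$ is an integer combination of $1,\tr X,\ldots,\tr X^q$ with non-negative coefficients of sum at most $2^q$. So each embedded system contributes a weight of at most $2^{k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmIntro}]
By Lemma~\ref{lemFN}, the preimage $W\subseteq\Omega$ of the given open set is open and non-empty. Take either of the points provided by Theorem~\ref{thmMain} for $N=4^{k+1}$. Recall that $|\tr\rho(\gamma)|=2\cosh(\ell(\gamma)/2)$.

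Let $\gamma\neq\gamma'$ be simple closed geodesics, and suppose $q\,\ell(\gamma)=q'\ell(\gamma')$ for positive integers $q,q'$. Then $T_{q\gamma}\pm T_{q'\gamma'}=0$ for one of the signs. This sum has weight $2$, which contradicts~\eqref{eqNonvanishing}.

Now let $\gamma$ and $\gamma'$ have equal length and at most $k$ self-intersections each. Then $\tr\rho(\gamma)\pm\tr\rho(\gamma')$ vanishes at our point for one of the signs. By Lemma~\ref{lemSmoothing} this function comes from a formal sum of weight at most $N$. By~\eqref{eqNonvanishing} the formal sum is zero, so the function vanishes on all of $\Omega$. Hence the two lengths agree on a dense subset of $\Teich$, and by continuity on all of $\Teich$.
\end{proof}

\subsection{Orbits of the mapping class group}

\begin{corollary}[Orbits that avoid a hypersurface]
Let $\gamma_1,\ldots,\gamma_s$ be closed curves and $P\in\ZZ[x_1,\ldots,x_s]$. Suppose that $P(\cosh\ell(\gamma_1),\ldots,\cosh\ell(\gamma_s))$ does not vanish identically on $\Teich$. Then there are dense sets of rational and of integral surfaces on whose entire mapping class group orbits it has no zero.
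\end{corollary}

\begin{proof}
We have $2\cosh\ell(\gamma)=\tr\rho(\gamma^2)$. Smoothing as in Lemma~\ref{lemSmoothing} writes $2^{\deg P}$ times the given function as $\sum n_MT_M$, for a non-zero formal sum of some weight $N$. If we replace the curves $\gamma_i$ by their images under a mapping class $\phi$, the same smoothings give $\sum n_MT_{\phi(M)}$, which also has weight $N$. Now apply Theorem~\ref{thmMain}.
\end{proof}

\subsection{Example: a rational Markov tree}\label{secExample}

For simple curves on the once-punctured torus, three primes suffice. The triple $(83/35,\,83/21,\,83/15)$ is a positive solution of $x^2+y^2+z^2=xyz$. So it consists of the traces of the simple curves with homology classes $(1,0)$, $(0,1)$ and $(1,-1)$ on a once-punctured hyperbolic torus $Y$, see~\cite[Sect.~4]{Goldman}. We claim that the trace of the simple curve in the primitive class $(a,b)$ has denominator exactly
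\begin{equation}\label{eqDenominator}
3^{|b|}\,5^{|a|}\,7^{|a+b|}.
\end{equation}
These exponents determine $\pm(a,b)$, so $\mult(Y)=1$.

To prove the claim, let $(v,w)$ be a basis of $\ZZ^2$, and let $x,y,z,z'$ be the traces for $v$, $w$, $v-w$, $v+w$. Then $z'=xy-z$ and $zz'=x^2+y^2$. Start with two consecutive vectors of the list $(1,0),(0,1),(-1,1),(-1,0)$, and repeatedly replace $(v,w)$ by $(v,v+w)$ or $(v+w,w)$. This reaches all primitive classes up to sign. By induction we may assume the claim for $x$, $y$ and $z$.

Fix one of the three primes, and let $\psi$ be the corresponding linear form $b$, $a$ or $a+b$. The numbers $\psi(v)$ and $\psi(w)$ never have opposite signs. If both are non-zero, then the prime occurs in the denominator of $xy$ with exponent $|\psi(v+w)|>|\psi(v-w)|$, and we use $z'=xy-z$. If $\psi(v)=0$, then $|\psi(w)|=1$. The exponents for $x,y,z$ are thus $0,1,1$, and $z'=(x^2+y^2)/z$ has exponent $1$. The case $\psi(w)=0$ is symmetric. No other prime can enter the denominators, so~\eqref{eqDenominator} follows.

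\section{Discussion}

\subsection{Limits of the method}\label{secLimits}

\paragraph{Unbounded self-intersections.}
If $S$ has a puncture, then no rational surface satisfies part~2 of Theorem~\ref{thmIntro} for all $k$ at once. Indeed, normalize a parabolic element to $P=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Let $X$ be the holonomy of $c_1$, and let $c\neq0$ be its lower left entry. For positive integers $q,q'$ we have
\[
\tr(P^{-q}XPX^{-1})=2+qc^2,\qquad \tr(P^{-q'}X^2PX^{-2})=2+q'(\tr X)^2c^2.
\]
The two lengths agree exactly where $(\tr X)^2=q/q'$. On a given rational surface this holds for suitable $q,q'$, but it does not hold on all of $\Teich$.

\paragraph{Arithmetic surfaces.}
Our surfaces have unbounded traces at many places of their field of definition. For an arithmetic surface this happens only at the places that define the surface itself. So our argument does not apply to the modular torus, and it proves neither the Markov uniqueness conjecture nor Rivin's conjecture in general.

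\subsection{Future problems}

\paragraph{Degrees.}
Theorem~\ref{thmMB} gives no bound for $[E:\QQ]$. What is the smallest degree of the trace field of an integral surface of genus $g$ with $\mult(Y)=1$?

\paragraph{The full length spectrum.}
Is there a closed surface with algebraic traces on which any two closed geodesics of equal length are length equivalent?

\end{document}
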